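\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\h}{h}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\ind}{ind}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Multiplicative dependence on varieties of arbitrary dimension}
\author{Claude}
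\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider rational functions on a variety of dimension $d$ that are multiplicatively independent modulo constants. We prove that the points of bounded degree at which their values satisfy $d$ independent multiplicative relations are never Zariski dense. This is one relation fewer than in the Zilber--Pink conjecture, and it is best possible. The result follows from a height bound, valid on every subvariety of $\Gm^n$, that extends Habegger's Bounded Height Theorem to the anomalous locus. We give applications to consecutive multiplicatively dependent tuples of any length.
\end{abstract}

\maketitle

\section{Introduction}

For an $n$-tuple $x=(x_1,\ldots,x_n)$ of non-zero algebraic numbers and $\lambda\in\Z^n$, we write
\[
 x^\lambda=x_1^{\lambda_1}\cdots x_n^{\lambda_n},
\]
and we let $r(x)$ be the rank of the lattice of all $\lambda$ with $x^\lambda=1$. Thus $r(x)$ counts the independent multiplicative relations among the entries, and $x$ is \textit{multiplicatively dependent} exactly when $r(x)\geq 1$.

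Vukusic and Ziegler \cite{VZ}, and then Bennett, Pink and Vukusic \cite{BPV}, studied tuples of integers $1<a_1<\dots<a_n$ for which several consecutive translates $(a_1+t,\ldots,a_n+t)$ are multiplicatively dependent. It is easy to make $n-1$ translates dependent. Given shifts $t_1,\ldots,t_{n-1}$, take $a_1$ large and
\begin{equation}\label{eq:easy}
 a_{j+1}=(a_1+t_j)^{N_j}-t_j \qquad (1\leq j\leq n-1).
\end{equation}
As $a_1$ and the exponents vary, these tuples are Zariski dense in $n$-space. With $n$ translates, examples are much rarer. For $n=2$ the only one is $(2,8)$. For $n=3$ there are the two infinite families
\begin{equation}\label{eq:families}
 (2,\,8,\,2^k5^l-2) \qquad\text{and}\qquad (2,\,2^k-2,\,2^{2k}-2^{k+1}).
\end{equation}
The triples with $a_1=2$ are classified in \cite{BPV}, where it is also asked whether infinitely many triples lie outside these families.

In such problems the exponents are unknown, and there are as many multiplicative relations as there are variables. This suggests the following general question. We call rational functions $f_1,\ldots,f_n$ \textit{multiplicatively independent modulo constants} if they are non-zero and $f^\lambda$ is non-constant for every $\lambda\neq 0$.

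\begin{quest}\label{quest}
Let $f=(f_1,\ldots,f_n)$ be such a tuple of functions on a variety of dimension $d\geq1$. Can the rational points $p$ with $r(f(p))\geq d$ be Zariski dense?
\end{quest}

For $d=1$ the answer is no, because Bombieri, Masser and Zannier \cite{BMZ99} showed that these points have bounded height. See \cite{DS,OSSZ} for further work on functions of one variable. In higher dimension the height need not be bounded, as \eqref{eq:families} shows. The obstruction was identified in \cite{BMZ07}.

\begin{defi}
Let $X\subseteq\Gm^n$ be irreducible of dimension $d$. An irreducible subvariety $Y\subseteq X$ is \textit{anomalous} if it lies in a coset of a subtorus of some codimension $s$, and $\dim Y>\max\{0,d-s\}$.
\end{defi}

\begin{thm}[Habegger, 2009 \cite{Hab}]\label{thm:Habegger}
Let $X\subseteq\Gm^n$ be irreducible of dimension $d$ and defined over $\Qbar$. The points $x\in X(\Qbar)$ with $r(x)\geq d$ that lie on no anomalous subvariety have bounded height.
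\end{thm}

Many natural varieties are covered by their anomalous subvarieties, and for them Theorem~\ref{thm:Habegger} is empty. This is so for the variety of all points $(a_i+t_j)_{1\leq i,j\leq n}$ when $n\geq2$, since fixing $a_1$ lowers the dimension by one but fixes $n$ coordinates. Amoroso, Masser and Zannier \cite{AMZ} obtained height bounds in another degenerate situation, that of finitely generated groups depending on one parameter.

Our main result covers all varieties and all points. Here $\h$ is the absolute logarithmic height, $|\cdot|$ is the maximum norm, and $\dim_x$ is the local dimension at $x$. A sublattice $\Lambda\subseteq\Z^n$ is primitive if $\Z^n/\Lambda$ is torsion-free.

\begin{thm}\label{thm:main}
For all positive integers $n,\delta$ there is a constant $c=c(n,\delta)$ with the following property. Let $X\subseteq\Gm^n$ be defined by polynomials over $\Qbar$ of degree at most $\delta$ and height at most $H$, where $H\geq1$, and let $x\in X(\Qbar)$. Then there is a basis $\lambda_1,\ldots,\lambda_s$ of a primitive sublattice of $\Z^n$, with $0\leq s\leq n$ and
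\[
 |\lambda_i|\leq c,\qquad \h(x^{\lambda_i})\leq cH \qquad (1\leq i\leq s),
\]
such that either $s=n$, or the fibre $X'=\{z\in X\colon z^{\lambda_i}=x^{\lambda_i}\text{ for }1\leq i\leq s\}$ satisfies
\begin{equation}\label{eq:main}
 \dim_x X'>\max\{0,\,r(x)-s\}.
\end{equation}
\end{thm}

Suppose that $X$ is irreducible of dimension $d$ and that $r(x)\geq d$. If $s=n$, then $x$ has bounded height. Otherwise \eqref{eq:main} says that $x$ lies on an anomalous subvariety, so we recover Theorem~\ref{thm:Habegger}. The new information is that \textit{this anomalous subvariety is cut out by a coset of bounded height}. In particular, the points of bounded degree with $r(x)\geq d$ lie in a finite union of points and anomalous subvarieties. This answers Question~\ref{quest} in every dimension.

\begin{thm}\label{thm:nondense}
Let $Y$ be a geometrically irreducible variety of dimension $d\geq1$ over a number field, and let $f_1,\ldots,f_n\in\Qbar(Y)$ be multiplicatively independent modulo constants. Let $D\geq1$. Then every point $p\in Y(\Qbar)$ of degree at most $D$, at which the $f_i$ are defined and non-zero and $r(f(p))\geq d$, satisfies one of finitely many equations
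\[
 f(p)^\lambda=\gamma \qquad (\lambda\in\Z^n\setminus\{0\},\ \gamma\in\Qbar^\times).
\]
In particular, these points are not Zariski dense in $Y$.
\end{thm}

By \eqref{eq:easy}, the number $d$ cannot be replaced by $d-1$. Independence modulo constants is needed, as $f=(z,2)$ on $\Gm$ shows. The bound on the degree is needed as well, since torsion points are dense in $\Gm^d$. This is why the Zilber--Pink conjecture \cite{Zil,BMZ07}, which concerns all algebraic points, asks for $d+1$ relations. It makes no prediction about Question~\ref{quest}.

Applying Theorem~\ref{thm:nondense} to a power of $Y$, we can allow constants at the price of one more relation.

\begin{cor}\label{cor:Gamma}
In the situation of Theorem~\ref{thm:nondense}, let $\Gamma\subset\Qbar^\times$ be a finitely generated group. The points $p$ of degree at most $D$ with $f(p)^\lambda\in\Gamma$ for $d+1$ linearly independent vectors $\lambda$ are not Zariski dense in $Y$.
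\end{cor}

This is the Zilber--Pink statement for points of bounded degree in tori, and it contains Laurent's theorem \cite{Lau} for finitely generated groups. For earlier results with $d+1$ relations see Maurin \cite{Mau}. We make no claim of priority in that range, as our subject is the borderline case of $d$ relations.

For translates of tuples we obtain the following.

\begin{thm}\label{thm:translates}
Let $n$ and $D$ be positive integers.
\begin{enumerate}[(i)]
\item Let $t_1,\ldots,t_n$ be distinct integers. The $n$-tuples of algebraic numbers of degree at most $D$, whose translates by $t_1,\ldots,t_n$ have non-zero entries and are all multiplicatively dependent, lie on finitely many hypersurfaces
\[
 \prod_{i,j}(a_i+t_j)^{\lambda_{ij}}=\gamma .
\]
\item There is a number $T=T(n,D)$ such that, for any distinct algebraic numbers $a_1,\ldots,a_n$ of degree at most $D$, there is an integer $0\leq t\leq T$ for which $a_1+t,\ldots,a_n+t$ are non-zero and multiplicatively independent.
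\end{enumerate}
\end{thm}

So $n$ is exactly the number of dependent translates at which density is lost. Moreover, a run of consecutive dependent $n$-tuples of distinct integers has length bounded in terms of $n$ alone. For one fixed tuple, the finiteness of the set of dependent translates is in \cite{DS}. Our proofs use compactness and give no values for the constants. We do not determine the hypersurfaces in (i), so we do not settle the finiteness question of \cite{BPV} for triples.

The proof of Theorem~\ref{thm:main} is based on the method of Vojta \cite{Voj} and Faltings \cite{Fal}. That method needs several points of rapidly increasing height. We obtain them from the single point $x$, by sorting the monomials $x^\lambda$ according to the order of magnitude of their heights. Each order of magnitude gives a point on a variety whose coefficients have height of smaller order. The resulting inequality, Proposition~\ref{prop:key}, is close in spirit to R\'emond's generalized Vojta inequality \cite{Rem} and to the version of Ange and Dill (see \cite{Dill}), which has a separate height condition for each factor. The use of Ax's theorem to control real limits of lattices of relations follows Habegger \cite{Hab}.

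Section~\ref{sec:prelim} lists the known results that we use. Section~\ref{sec:geometry} contains two geometric lemmata, and the central proposition is proved in Section~\ref{sec:key}. We deduce Theorem~\ref{thm:main} in Section~\ref{sec:main}, and the remaining statements in Section~\ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

We first fix our conventions on heights. Then we state the tools from Diophantine approximation and two results on logarithms of functions. Finally, we set up the language of ultrapowers.

\subsection{Heights}

A sum $\sum_v$ runs over the places of a number field $K$ containing all the numbers involved, with weights $[K_v:\Q_v]/[K:\Q]$. The absolute values $|\cdot|_v$ extend the usual ones on $\Q$. For a tuple $x$ and a non-zero polynomial $F$ we put
\[
 \h(x)=\sum_v\log\max\{1,|x_1|_v,\ldots,|x_n|_v\},\qquad \h(F)=\sum_v\log|F|_v,
\]
where $|F|_v$ is the largest absolute value of a coefficient. The projective height of a non-zero vector is defined in the same way as $\h(F)$. A root $\xi$ of a non-zero polynomial $F$ in one variable satisfies
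\begin{equation}\label{eq:root}
 \h(\xi)\leq\h(F)+\log2 .
\end{equation}
For $x\in(\Qbar^\times)^n$ and a real vector $w\in\R^n$ we define
\[
 \h(x^w)=\frac12\sum_v\Big|\sum_{l=1}^n w_l\log|x_l|_v\Big| .
\]
This is a seminorm in $w$, bounded by $n|w|\h(x)$. By the product formula, it is the usual height when $w\in\Z^n$.

The next lemma is a standard form of Eisenstein's theorem.

\begin{lem}\label{lem:Eisenstein}
Let $F\in\Qbar[u_1,\ldots,u_e,U]$ have degree at most $\delta$, with $F(0,0)=0$ and $\partial_UF(0,0)\neq0$. Let $\varphi(u)$ be the power series with $\varphi(0)=0$ and $F(u,\varphi(u))=0$. Then there are numbers $B_v\geq1$ with
\[
 \sum_v\log B_v\leq 2\h(F)+C(e,\delta)
\]
and the following properties. At a finite place, the coefficient of $u^\kappa$ in $\varphi$ has absolute value at most $B_v^{\kappa_1+\dots+\kappa_e}$. At an infinite place, $\varphi$ converges and $|\varphi|_v\leq1/2$ on the polydisc of radius $1/B_v$.
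\end{lem}

\begin{proof}
Normalize $F=U-\Phi(u,U)$ so that $\Phi$ contains neither of the monomials $1$ and $U$. Put $B_v=C_v|F|_v^2$, where $C_v=1$ at finite places and $C_v\geq4$ is large in terms of $e,\delta$ at infinite places. Rescale $u$ by a scalar of absolute value $B_v^{-1}$ and $U$ by one of absolute value $B_v^{-1/2}$. The equation becomes $U'=\Phi'(u',U')$, where all coefficients of $\Phi'$ have absolute value at most $C_v^{-1/2}$. At a finite place its solution has integral coefficients. At an infinite place, $\Phi'(u',\cdot)$ is a contraction of the unit disc for every $u'$ in the unit polydisc.
\end{proof}

\subsection{Siegel's lemma and the product theorem}

\begin{lem}[Bombieri and Vaaler, see {\cite[Section 2.9]{BG}}]\label{lem:Siegel}
Consider at most $N/2$ homogeneous linear equations in $N$ unknowns over a number field $K$. If the tuple of all their coefficients has height at most $E$, then there is a non-zero solution in $K^N$ of projective height at most $E+\log N+C(K)$.
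\end{lem}

Let $Q$ be a non-zero polynomial in blocks of variables $y_1,\ldots,y_m$, where $y_i$ consists of $e_i\geq1$ variables. Its \textit{index} at a point, with respect to positive weights $d_1,\ldots,d_m$, is the least value of
\[
 \frac{|\kappa_1|_1}{d_1}+\dots+\frac{|\kappa_m|_1}{d_m}
\]
over the exponents $\kappa=(\kappa_1,\ldots,\kappa_m)$ occurring in the Taylor expansion of $Q$ at that point. Here $|\cdot|_1$ is the sum of the absolute values of the entries.

\begin{thm}[Faltings, 1991 {\cite[Section 3]{Fal}}; see Evertse \cite{Eve}]\label{thm:product}
Given $e_1,\ldots,e_m$ and $\eps>0$, there is a constant $C$ with the following property. Let $d_1,\ldots,d_m$ be integers with $d_m\geq C$ and $d_i\geq Cd_{i+1}$ for $i<m$. Let $Q\neq0$ be a polynomial over $\Qbar$ of degree at most $d_i$ in $y_i$, whose index at an algebraic point $(p_1,\ldots,p_m)$ with respect to the $d_i$ is at least $\eps$. Then, for some $i$, there is a non-zero polynomial $G\in\Qbar[y_i]$ with
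\[
 G(p_i)=0,\qquad \deg G\leq C,\qquad d_i\h(G)\leq C\,(d_1+\dots+d_m+\h(Q)).
\]
\end{thm}

In the references, the point is shown to lie on a proper product subvariety of $\mathbb P^{e_1}\times\dots\times\mathbb P^{e_m}$ whose factors satisfy such bounds for their degrees and heights. The polynomial $G$ comes from the Chow form of a proper factor. The case $m=1$ follows from the case $m=2$ by adding a variable of weight $1$ and giving it a value of very large height.

\subsection{Logarithms of functions}

\begin{thm}[Ax, 1971 {\cite[Theorem 3]{Ax}}]\label{thm:Ax}
Let $\ell_1,\ldots,\ell_N$ be holomorphic functions on a connected complex manifold. Suppose that they span a $\Q$-vector space of dimension $k$ modulo constants, and that their Jacobian matrix has generic rank $g$. Then
\[
 \trdeg_\C\C(\ell_1,\ldots,\ell_N,\exp\ell_1,\ldots,\exp\ell_N)\geq k+g .
\]
\end{thm}

\begin{lem}\label{lem:residue}
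Let $U$ be the complement of a simple normal crossings divisor in a smooth complex projective variety of dimension $e$, and let $U\to\Gm^N$ be a morphism. Let $\omega$ be the pull-back of a translation invariant $e$-form. If $\omega\neq0$, then $\omega$ has a non-zero $e$-fold residue at some point where $e$ components of the divisor meet.
\end{lem}

\begin{proof}
This follows from Deligne's mixed Hodge theory \cite{Del}. The form $\omega$ has logarithmic poles, so its class in $H^e(U,\C)$ is non-zero \cite[3.2.13, 3.2.14]{Del}. If all $e$-fold residues vanished, this class would have weight at most $2e-1$, by the description of the weight filtration through the logarithmic complex \cite[3.2.5]{Del}. But it comes from $H^e(\Gm^N,\C)$, which is pure of weight $2e$. This is impossible, since morphisms of mixed Hodge structures are strict \cite[2.3.5]{Del}.
\end{proof}

\subsection{Ultrapowers}\label{sec:ultra}

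Fix a non-principal ultrafilter on the positive integers. A statement holds for \textit{almost all} $j$ if it holds on a set in this ultrafilter. For sequences $a,b$ of non-negative reals, we write $a=O(b)$ if, for some real $C$, we have $a_j\leq Cb_j$ for almost all $j$. We write $a=o(b)$ if this is so for every $C>0$. If $a=o(b)$ fails, then $b=O(a)$.

Let $\K$ be the algebraically closed field of sequences in $\Qbar$, taken modulo equality for almost all $j$. Heights of its elements are taken termwise. By \eqref{eq:root}, the sets
\[
 \{\xi\in\K\colon\h(\xi)=O(H)\}\qquad\text{and}\qquad\{\xi\in\K\colon\h(\xi)=o(H)\}
\]
are algebraically closed subfields, the first when $H\geq1$ and the second when $1=o(H)$.

Any finite collection of varieties, maps and points over $\K$ gives a corresponding collection over $\Qbar$ for almost all $j$. A constructible condition on the coefficients holds over $\K$ if and only if it holds for almost all $j$ (a case of \L o\'s's theorem). This applies to irreducibility, smoothness and local dimension, and to a map being birational, or finite and \'etale of a given degree.

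\section{Real subspaces and products of varieties}\label{sec:geometry}

In this section, $Z_i\subseteq\Gm^{n_i}$ for $1\leq i\leq m$ are irreducible varieties of dimension $e_i\geq1$, defined over an algebraically closed subfield $k$ of $\C$. We put
\[
 Z=Z_1\times\dots\times Z_m,\qquad N=n_1+\dots+n_m,\qquad e=e_1+\dots+e_m .
\]
A vector $w\in\R^N$ gives the $1$-form $\omega_w=\sum_l w_l\,dz_l/z_l$ on $Z$. For a subspace $W\subseteq\R^N$, let $\rho(W)$ be the dimension of the complex span of the $\omega_w$, $w\in W$, at a general point of $Z$. If $W$ is rational, then $\rho(W)$ is the transcendence degree of the functions $z^\lambda$, $\lambda\in W\cap\Z^N$, on $Z$. We call a subspace \textit{split} if it is a direct sum of subspaces of the blocks $\R^{n_i}$.

\begin{lem}\label{lem:split}
If $\rho(W)<\dim W$, then there is a split rational subspace $M\subseteq\R^N$ with
\begin{equation}\label{eq:degenerate}
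 \rho(M)<\dim(W\cap M).
\end{equation}
\end{lem}

\begin{proof}
We first find a rational $M$, not necessarily split. Choose a smooth point $p\in Z(\C)$ at which the generic rank is attained for $W$ and for each of the countably many rational subspaces. Near $p$, the fibre through $p$ of the functions $w\cdot\log z$, $w\in W$, is a connected complex manifold $V$ of dimension $e-\rho(W)$.

Let $M$ be the real span of all $\lambda\in\Z^N$ such that $z^\lambda$ is constant on $V$. The fibre of these monomials in $Z$ has dimension $e-\rho(M)$ at $p$. So the coordinates $z_l$ have transcendence degree at most $e-\rho(M)$ on $V$. The functions $\log z_l$ have transcendence degree at most $N-\dim(W+M)$ on $V$. Modulo constants they span a $\Q$-space of dimension $N-\dim M$. Theorem~\ref{thm:Ax} gives
\[
 e-\rho(M)+N-\dim(W+M)\geq N-\dim M+e-\rho(W).
\]
Hence $\dim(W\cap M)\geq\rho(M)+\dim W-\rho(W)>\rho(M)$.

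For $\tau>0$, let $\sigma_\tau$ multiply the $i$-th block of $\R^N$ by $\tau^i$. Since $Z$ is a product, $\rho$ is invariant under $\sigma_\tau$. We may therefore apply the first part to every $\sigma_\tau W$. Some rational subspace $M$ occurs for infinitely many $\tau$, and for these $\tau$ we have
\[
 \dim(W\cap\sigma_\tau^{-1}M)>\rho(M).
\]
This is an algebraic condition on $\tau$, so it holds for all $\tau>0$. A basis of $M$ in echelon form shows that $\sigma_\tau^{-1}M$ tends to a split rational subspace $M'$ as $\tau\to\infty$. In the limit, the dimension of the intersection with $W$ cannot fall, and the rank at a fixed point of $Z$ cannot rise. So $\dim(W\cap M')>\rho(M)\geq\rho(M')$.
\end{proof}

\begin{lem}\label{lem:corner}
Suppose that $\dim W=\rho(W)=e$. Then for each $i$ there are a smooth variety over $k$ birational to $Z_i$, a $k$-point $p_i$ on it with local parameters $s_i=(s_{i,1},\ldots,s_{i,e_i})$, and a linear map $\nu_i\colon\Z^{n_i}\to\Z^{e_i}$, such that
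\begin{enumerate}[(i)]
\item for $\lambda\in\Z^{n_i}$, the monomial $z_i^\lambda$ is $s_i^{\nu_i(\lambda)}$ times a unit at $p_i$;
\item the map $\nu=\nu_1\oplus\dots\oplus\nu_m$ induces an isomorphism $W\to\R^e$.
\end{enumerate}
\end{lem}

\begin{proof}
Compactify the smooth locus of each $Z_i$ over $k$ by a simple normal crossings divisor, and take the product. Let $\omega\neq0$ be the wedge product of the $\omega_w$ over a basis of $W$. Lemma~\ref{lem:residue} gives a point $(p_1,\ldots,p_m)$ at which $\omega$ has a non-zero $e$-fold residue. Each $p_i$ lies on $e_i$ boundary components, and we take their local equations as $s_i$. The coordinates have no zeros or poles away from the boundary, so (i) holds for a unique $\nu_i$. Up to sign, the residue is the determinant of $\nu$ on the chosen basis of $W$. This proves (ii).
\end{proof}

Property (i) implies that \textit{monomials $z^\lambda$ with distinct values $\nu(\lambda)$ are linearly independent on $Z$}. Indeed, when a linear combination is expanded at $(p_1,\ldots,p_m)$, the lexicographically least term cannot cancel.

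\section{Points whose heights have different orders of magnitude}\label{sec:key}

We use the notation of Section~\ref{sec:ultra}.

\begin{prop}\label{prop:key}
Let $m\geq1$, and let $H_1,\ldots,H_m$ be sequences of positive reals with $1=o(H_1)$ and $H_i=o(H_{i+1})$ for $i<m$. Put $F_i=\{\xi\in\K\colon\h(\xi)=o(H_i)\}$. Let $x_i\in(\K^\times)^{n_i}$, where $n_i\geq1$, satisfy
\[
 \h(x_i)=O(H_i)\qquad\text{and}\qquad x_i^\lambda\notin F_i\quad\text{for all }\lambda\in\Z^{n_i}\setminus\{0\}.
\]
Let $e_i=\trdeg_{F_i}F_i(x_i)$. Then the real vector space
\[
 W_0=\big\{(w_1,\ldots,w_m)\in\R^{n_1}\oplus\dots\oplus\R^{n_m}\colon \h(x_1^{w_1/H_1}\cdots x_m^{w_m/H_m})=o(1)\big\}
\]
has dimension less than $e_1+\dots+e_m$.
\end{prop}

The rest of this section is devoted to the proof. We first remove a possible degeneracy. Then we construct an auxiliary relation, show that its coefficients do not all vanish to high order at our point, and compare heights.

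\subsection{Reduction to the non-degenerate case}

Suppose that the proposition fails, and take a counterexample with $N=\sum n_i$ minimal. Put $x=(x_1,\ldots,x_m)$ and $e=\sum e_i$, and choose a subspace $W\subseteq W_0$ of dimension $e$.

Let $Z_i\subseteq\Gm^{n_i}$ be the smallest subvariety defined over $F_i$ that contains $x_i$. Since $F_i$ is algebraically closed, $Z_i$ is geometrically irreducible, of dimension $e_i\geq1$. All the $Z_i$ are defined over a countable algebraically closed subfield of $\K$. We embed this field in $\C$, so that Section~\ref{sec:geometry} applies to $Z=\prod Z_i$.

Assume that $\rho(W)<e$, and let $M=\bigoplus M_i$ be given by Lemma~\ref{lem:split}. By \eqref{eq:degenerate}, $M$ is neither $0$ nor $\R^N$. Replace $x_i$ by the tuple of the $x_i^\lambda$, with $\lambda$ running through a basis of $M_i\cap\Z^{n_i}$, and discard the blocks with $M_i=0$. The hypotheses of the proposition still hold. The new transcendence degrees add up to $\rho(M)$, and the new space $W_0$ is isomorphic to $W_0\cap M$. By \eqref{eq:degenerate} we have a smaller counterexample, which is impossible.

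Hence $\rho(W)=e$, and we fix a map $\nu$ as in Lemma~\ref{lem:corner}. Property (i) of that lemma only has to be checked on the $N$ coordinates, so it persists over $\Qbar$ for almost all $j$. For these $j$, monomials with distinct values of $\nu$ are linearly independent on $Z$, however large their exponents are.

\subsection{Notation and parameters}\label{sec:notation}

Among the coordinates $z_{i,l}$ of $\Gm^{n_i}$, choose a transcendence basis $y_i=(y_{i,1},\ldots,y_{i,e_i})$ of $F_i(Z_i)$ over $F_i$. Write $y=(y_1,\ldots,y_m)$. Then
\begin{equation}\label{eq:independent}
 \text{the entries of $y_i(x)$ are algebraically independent over $F_i$.}
\end{equation}
It follows that $y_i\colon Z_i\to\Aff^{e_i}$ is finite and \'etale above a neighbourhood of $y_i(x)$. Also, each coordinate $z_{i,l}$ satisfies an irreducible equation $G_{i,l}(y_i,z_{i,l})=0$ over $F_i$, whose derivative in the last variable does not vanish at $x$.

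Fix a basis of $F_i(Z_i)$ over $F_i(y_i)$. In this basis, multiplication by $z_{i,l}^{\pm1}$ is given by a matrix $g_i^{-1}R_{i,l}^{\pm}$, where $g_i\neq0$ and the entries of $R_{i,l}^\pm$ lie in $F_i[y_i]$. Let $E_i$ be one plus the height of the tuple of all coefficients of these polynomials. Then $E_i=o(H_i)$.

Put $H=H_m$ and $a_i=\lfloor H/H_i\rfloor$, so that
\[
 a_m=1,\qquad a_{i+1}=o(a_i),\qquad a_iH_i=(1-o(1))H .
\]
Let $A$ be the linear map that multiplies the $i$-th block of $\R^N$, or of $\R^e$, by $a_i$. It commutes with $\nu$. For $w\in W$ we have $\h(x^{Aw})=o(H)$. So, if $w^{(1)},\ldots,w^{(e)}$ is a basis of $W$, the positive quantity
\[
 \eta=\sum_{i=1}^m\frac{E_i}{H_i}+\frac1H\sum_{k=1}^e\h\big(x^{Aw^{(k)}}\big)
\]
is $o(1)$. Note that
\begin{equation}\label{eq:eta}
 \sum_{i=1}^m a_i\leq\sum_{i=1}^m a_iE_i\leq\eta H .
\end{equation}

From now on we work over $\Qbar$, at an index $j$ for which all the properties above hold, and we omit $j$ from the notation. We will use a small real number $\eps>0$ and a large integer $L$. The order of choice is first $\eps$, then $j$, and then $L$. The positive constants $c_1,c_2,\ldots$ are independent of $\eps$, $j$ and $L$. Since $L$ is chosen last, any quantity that is at most a multiple of $\log L$ for fixed $j$ may be assumed to be less than $\eta LH$. Finally, put
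\[
 \Delta=\prod_{i=1}^m(La_i)^{e_i}.
\]

\subsection{An auxiliary relation}

We start with a large supply of independent monomials that have small height at $x$.

\begin{lem}\label{lem:S}
There is a set $S\subset\Z^N$ with $\#S\geq c_1\Delta$, on which $\nu$ is injective, such that the $i$-th block of every $\lambda\in S$ satisfies $|\lambda_i|\leq La_i$, and
\begin{equation}\label{eq:heightS}
 \sum_v\log\max_{\lambda\in S}|x^\lambda|_v\leq c_2\eta LH .
\end{equation}
\end{lem}

\begin{proof}
For each $w\in W$ with $|w|\leq1/2$, choose $\lambda(w)\in\Z^N$ with $|\lambda(w)-LAw|\leq1/2$. Since $\nu$ maps $W$ isomorphically onto $\R^e$, the points $\nu(LAw)=LA\nu(w)$ fill a set whose volume is a fixed positive multiple of $\Delta$. Each of them is within bounded distance of $\nu(\lambda(w))$. So $\nu(\lambda(w))$ takes at least $c_1\Delta$ values, and we let $S$ contain one $\lambda(w)$ for each value. The bound for the blocks is clear.

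The coordinates of $w$ in the basis $w^{(k)}$ are bounded. Hence the left hand side of \eqref{eq:heightS} is at most a constant times
\[
 L\sum_{k=1}^e\h\big(x^{Aw^{(k)}}\big)+\h(x).
\]
Each of these two terms is at most $\eta LH$ for large $L$.
\end{proof}

Now let $\lambda\in\Z^N$ satisfy $|\lambda_i|\leq2La_i$ for all $i$. Consider multiplication by
\[
 z^\lambda\prod_{i=1}^m g_i^{2n_iLa_i}
\]
on the field $\Qbar(Z)$, viewed as a vector space over $\Qbar(y)$ with the tensor product of our bases. Call its matrix $R(\lambda)$. It is a Kronecker product of $m$ matrices, of which the $i$-th is a product of $2n_iLa_i$ factors taken from $g_i$ and the $R_{i,l}^\pm$. Therefore $R(\lambda)$ has fixed size, and
\begin{equation}\label{eq:degR}
 \text{its entries are polynomials of degree at most $c_3La_i$ in $y_i$.}
\end{equation}
For matrices of polynomials, the largest absolute value of a coefficient is submultiplicative at finite places, and the sum of the absolute values of the coefficients is submultiplicative at infinite places. Together with \eqref{eq:eta}, this shows that
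\begin{equation}\label{eq:heightR}
 \text{the tuple of all coefficients of all the $R(\lambda)$ has height at most $c_4\eta LH$.}
\end{equation}

\begin{lem}\label{lem:aux}
There is a positive integer $J$, independent of $\eps$, $j$ and $L$, with the following property. Let $L$ be a large multiple of $J$, and put $\psi=z_{m,1}^{L/J}$. Then there are Laurent polynomials
\[
 P_k=\sum_{\lambda\in S}p_{k,\lambda}z^\lambda\qquad(0\leq k<J),
\]
not all vanishing identically on $Z$, such that
\begin{equation}\label{eq:aux}
 P_0+\psi P_1+\dots+\psi^{J-1}P_{J-1}=0\quad\text{on }Z,
\end{equation}
and such that the vector $(p_{k,\lambda})$ has projective height at most $c_5\eta LH$.
\end{lem}

\begin{proof}
Every monomial $z^\lambda$ occurring in \eqref{eq:aux} has $|\lambda_i|\leq2La_i$. So \eqref{eq:aux} says that a linear combination of the matrices $R(\lambda)$ vanishes. By \eqref{eq:degR}, this is a system of at most $c_6\Delta$ linear equations. It has $J\,\#S\geq Jc_1\Delta$ unknowns. We take $J=\lceil2c_6/c_1\rceil$ and apply Lemma~\ref{lem:Siegel}. The number field does not depend on $L$, and $\#S$ grows polynomially in $L$. So the height bound follows from \eqref{eq:heightR}. Some $P_k$ has a non-zero coefficient, and since $\nu$ is injective on $S$, this $P_k$ does not vanish identically on $Z$.
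\end{proof}

\subsection{The zero estimate}

The entries of $u=y-y(x)$ are local parameters on $Z$ at $x$. We expand a function $P$ that is regular at $x$ as $P=\sum_\kappa\partial_\kappa(P)\,u^\kappa$, and write $\ind(P)$ for its index with respect to the weights $La_1,\ldots,La_m$.

\begin{lem}\label{lem:zero}
Let $\eps>0$. For almost all $j$ and all large multiples $L$ of $J$, some $P_k$ has $\ind(P_k)<\eps$.
\end{lem}

\begin{proof}
Choose $P_k$ not identically zero on $Z$, and put
\[
 Q(y)=\det\sum_{\lambda\in S}p_{k,\lambda}R(\lambda).
\]
This is the norm of $P_k\prod_i g_i^{2n_iLa_i}$ from $\Qbar(Z)$ to $\Qbar(y)$, so $Q\neq0$. By \eqref{eq:degR}, it is a polynomial of degree at most $d_i=c_7La_i$ in $y_i$, where $c_7$ is an integer. By \eqref{eq:heightR} and Lemma~\ref{lem:aux}, we have $\h(Q)\leq c_8\eta LH$.

The map $y\colon Z\to\Aff^e$ is finite and \'etale above $y(x)$. So, as a power series in $u$, the norm is the product of the expansions at the points of the fibre. One of these points is $x$, and therefore $\ind(P_k)\leq\ind(Q)$.

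Suppose that $\ind(P_k)\geq\eps$. Then $Q$ has index at least $\eps/c_7$ at $y(x)$ with respect to the $d_i$. The ratios $d_i/d_{i+1}=a_i/a_{i+1}$ exceed any given constant for almost all $j$, and $d_m$ is large. By Theorem~\ref{thm:product} and \eqref{eq:eta}, there are an $i$ and a non-zero polynomial $G$ with
\begin{equation}\label{eq:G}
 G(y_i(x))=0,\qquad\deg G\leq C,\qquad\h(G)\leq C\eta H_i .
\end{equation}
Here $C$ depends on $\eps$, but not on $j$ or $L$.

Condition \eqref{eq:G} does not involve $L$. If it could be satisfied for almost all $j$, then it could be satisfied for almost all $j$ with the same $i$. After scaling one coefficient to $1$, these polynomials would define a non-zero polynomial over $F_i$ vanishing at $y_i(x)$, because $\eta=o(1)$. This contradicts \eqref{eq:independent}. So for almost all $j$ there is no $G$ as in \eqref{eq:G}, and the lemma follows.
\end{proof}

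\subsection{Finishing the proof of Proposition~\ref{prop:key}}

Among all $\kappa$ with $\partial_\kappa(P_k)\neq0$ for some $k$, choose one for which $\sum_i|\kappa_i|_1/(La_i)$ is minimal. By Lemma~\ref{lem:zero},
\begin{equation}\label{eq:kappa}
 |\kappa_i|_1\leq\eps La_i\qquad(1\leq i\leq m).
\end{equation}
We take the coefficient of $u^\kappa$ in \eqref{eq:aux}. By the minimality of $\kappa$, only the constant terms of the powers of $\psi$ contribute. Hence $\psi(x)$ is a root of the non-zero polynomial
\[
 \Psi(U)=\sum_{k=0}^{J-1}\partial_\kappa(P_k)\,U^k .
\]

It remains to bound the height of $\Psi$. Near $x$, write $z_{i,l}=x_{i,l}(1+\varphi_{i,l}(u_i))$. The series $\varphi_{i,l}$ is a root of the polynomial
\[
 G_{i,l}\big(y_i(x)+u_i,\ x_{i,l}(1+U)\big),
\]
which has fixed degree and height $O(H_i)$. Apply Lemma~\ref{lem:Eisenstein}, and let $B_{i,v}$ be the largest of the resulting numbers $B_v$ as $l$ varies. Then
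\begin{equation}\label{eq:B}
 \sum_v\log B_{i,v}\leq c_9H_i .
\end{equation}
For $\lambda\in S$ we have $z^\lambda=x^\lambda\prod_{i,l}(1+\varphi_{i,l})^{\lambda_{i,l}}$. Let $\theta_v$ be $1$ at infinite places and $0$ at finite places. The ultrametric inequality at finite places, and Cauchy's estimate at infinite places, give
\[
 |\partial_\kappa(z^\lambda)|_v\leq2^{\theta_v|\lambda|_1}\,|x^\lambda|_v\prod_{i=1}^mB_{i,v}^{|\kappa_i|_1}.
\]
By \eqref{eq:eta} we have $|\lambda|_1\leq N\eta LH$. With \eqref{eq:kappa} this yields
\[
 |\Psi|_v\leq\big(2^{N\eta LH}\,\#S\big)^{\theta_v}\cdot\max_{k,\lambda}|p_{k,\lambda}|_v\cdot\max_{\lambda\in S}|x^\lambda|_v\cdot\prod_{i=1}^mB_{i,v}^{\eps La_i}.
\]
We take logarithms and sum over $v$, using Lemma~\ref{lem:aux}, \eqref{eq:heightS}, \eqref{eq:B} and $a_iH_i\leq H$. By \eqref{eq:root}, we obtain
\[
 \frac LJ\h(x_{m,1})=\h(\psi(x))\leq\h(\Psi)+\log2\leq c_{10}(\eta+\eps)LH .
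\]
Thus, for every $\eps>0$, we have $\h(x_{m,1})\leq c_{10}J(\eta+\eps)H$ for almost all $j$. Since $\eta=o(1)$, this means that $\h(x_{m,1})=o(H_m)$. So $x_{m,1}\in F_m$, contrary to the hypothesis. This proves Proposition~\ref{prop:key}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Suppose that the theorem is false for some $n$ and $\delta$. For each $j$, choose a variety, a bound for its height and a point for which the conclusion fails with $c=j$. We may assume that the number of defining polynomials is bounded in terms of $n$ and $\delta$, and that each has a coefficient equal to $1$. We obtain a sequence $H_0\geq1$, a closed set $X\subseteq\Gm^n$ defined over the field
\[
 F_0=\{\xi\in\K\colon\h(\xi)=O(H_0)\},
\]
and a point $x\in X(\K)$. For almost all $j$, the number of independent relations has the same value $r$.

Consider the primitive sublattice
\[
 \Lambda_0=\{\lambda\in\Z^n\colon\h(x^\lambda)=O(H_0)\}.
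\]
Let $\lambda_1,\ldots,\lambda_s$ be a basis of it, and let $X'$ be the corresponding fibre through $x$. For almost all $j$, this basis satisfies the bounds of the theorem with $c=j$. So we have a contradiction if $s=n$. If $s<n$, we will obtain one by proving
\begin{equation}\label{eq:goal}
 \dim_xX'>\max\{0,r-s\}
\end{equation}
over $\K$, since this then holds for almost all $j$.

For $\lambda\notin\Lambda_0$, the set of all $\mu\in\Z^n$ with $\h(x^\mu)=O(\h(x^\lambda))$ is a primitive sublattice that strictly contains $\Lambda_0$. These sublattices are totally ordered by inclusion, so they form a finite chain
\[
 \Lambda_0\subsetneq\Lambda_1\subsetneq\dots\subsetneq\Lambda_m=\Z^n,\qquad m\geq1 .
\]
For $i\geq1$, put $H_i=\h(x^\lambda)$ for some $\lambda\in\Lambda_i\setminus\Lambda_{i-1}$. Then $H_{i-1}=o(H_i)$. For every $\mu\in\Lambda_i\setminus\Lambda_{i-1}$, we have both $\h(x^\mu)=O(H_i)$ and $H_i=O(\h(x^\mu))$.

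Extend $\lambda_1,\ldots,\lambda_s$ to a basis of $\Z^n$ adapted to this chain. In the corresponding coordinates on $\Gm^n$, we have $x=(x_0,x_1,\ldots,x_m)$, where $x_0$ has $s$ entries and $x_1,\ldots,x_m$ satisfy the hypotheses of Proposition~\ref{prop:key}. We use the notation $F_i$, $e_i$ and $W_0$ from there.

First we compare the $e_i$ with the fibre. The field $F_i$ contains $F_0(x_1,\ldots,x_{i-1})$, so
\[
 e_1+\dots+e_m\leq\trdeg_{F_0}F_0(x).
\]
The entries of $x_0$ lie in $F_0$, so $X'$ is defined over $F_0$. It therefore contains the smallest $F_0$-variety through $x$, and we get
\begin{equation}\label{eq:dim}
 e_1+\dots+e_m\leq\dim_xX'.
\end{equation}

Next we compare $W_0$ with the relations. Put $q=\max\{0,r-s\}$. For almost all $j$, there are $q$ independent relations that do not involve $x_0$. Hence the seminorm
\[
 w\longmapsto\h(x_1^{w_1/H_1}\cdots x_m^{w_m/H_m})
\]
vanishes on $q$ orthonormal vectors, which depend on $j$. Their limits along the ultrafilter are again orthonormal. Since $\h(x_i)=O(H_i)$, the seminorms are bounded by a fixed multiple of $|w|$, so the limits lie in $W_0$. Thus $q\leq\dim W_0$.

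Proposition~\ref{prop:key} and \eqref{eq:dim} now give
\[
 q\leq\dim W_0<e_1+\dots+e_m\leq\dim_xX'.
\]
This is \eqref{eq:goal}, and Theorem~\ref{thm:main} is proved.

\section{Proof of Theorems~\ref{thm:nondense} and \ref{thm:translates}}\label{sec:applications}

\subsection{Proof of Theorem~\ref{thm:nondense}}

Let $X\subseteq\Gm^n$ be the closure of the image of $f$, so that $\dim X\leq d$. Apply Theorem~\ref{thm:main} to $x=f(p)$. If $s=0$, then \eqref{eq:main} gives $r(x)<d$, contrary to assumption. Hence $s\geq1$. The non-zero vector $\lambda_1$ belongs to a finite set, and $f(p)^{\lambda_1}$ has bounded height and bounded degree. By Northcott's theorem it takes only finitely many values $\gamma$. Each equation $f^{\lambda_1}=\gamma$ defines a proper subvariety, since $f^{\lambda_1}$ is not constant.

\subsection{Proof of Corollary~\ref{cor:Gamma}}

Suppose that the set $\Sigma$ of points in question is dense, and let $k\geq1$ be an integer not less than the rank of $\Gamma$. Then $\Sigma^k$ is a dense set of points of bounded degree in $Y^k$. The $kn$ functions obtained from $f$ on the $k$ factors are multiplicatively independent modulo constants. At each point of $\Sigma^k$, the exponent vectors that give values in $\Gamma$ form a lattice of rank at least $k(d+1)$. The kernel of its map to $\Gamma$ has rank at least
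\[
 k(d+1)-k=\dim Y^k .
\]
This contradicts Theorem~\ref{thm:nondense}.

\subsection{Proof of Theorem~\ref{thm:translates}}

Part (i) is Theorem~\ref{thm:nondense} for the $n^2$ functions $a_i+t_j$ on $\Aff^n$. The $n$ translates give $n$ relations with disjoint supports, which are therefore independent.

For part (ii), let $\Sigma_T$ be the set of tuples of distinct algebraic numbers of degree at most $D$ for which no integer $0\leq t\leq T$ has the required property. Suppose that no $\Sigma_T$ is empty. The Zariski closures of these sets decrease, so they are eventually constant. Let $Y$ be an irreducible component of the limit. Then $\Sigma_T\cap Y$ is dense in $Y$ for every $T$, and the coordinates $a_1,\ldots,a_n$ are distinct functions on $Y$.

Let $I$ be the set of $i$ for which $a_i$ is not constant on $Y$. The other $a_i$ are distinct algebraic numbers. By Theorem~\ref{thm:nondense} with $d=1$, there is a $t_0\geq0$ such that
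\begin{equation}\label{eq:constants}
 \text{the numbers $a_i+t$, $i\notin I$, are non-zero and multiplicatively independent}
\end{equation}
for all integers $t\geq t_0$. If $Y$ is a point, this is already a contradiction. So let $\dim Y\geq1$.

We now choose integers $t_0<t_1<\dots<t_{n+1}$ such that the functions
\begin{equation}\label{eq:functions}
 a_i+t_j\qquad(i\in I,\ 1\leq j\leq n+1)
\end{equation}
are multiplicatively independent modulo constants. Work on a normal projective model of $Y$, and suppose that $t_1,\ldots,t_{j-1}$ have been chosen. Let $\mathcal D$ be the finite set of prime divisors that are zeros or poles of some $a_i$ with $i\in I$, of some difference $a_i-a_{i'}$ with $i\neq i'$, or of a function already chosen. On a given prime divisor, $a_i+t$ vanishes for at most one $t$. So we can choose $t_j$ such that no $a_i+t_j$ with $i\in I$ vanishes on a member of $\mathcal D$. Each of these functions has a zero, and that zero is neither a zero nor a pole of any other function chosen up to this step. Independence follows by induction.

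Let $\Gamma$ be generated by the constants $a_i+t_j$ with $i\notin I$ and $1\leq j\leq n+1$, and put $T=t_{n+1}$. Consider a point of $\Sigma_T\cap Y$ at which none of the functions \eqref{eq:functions} vanishes. Its translate by each $t_j$ satisfies a multiplicative relation, and by \eqref{eq:constants} this relation involves an index in $I$. We obtain $n+1$ monomials in the functions \eqref{eq:functions}, with non-empty disjoint supports, whose values lie in $\Gamma$. Such points are dense in $Y$, and $n+1>\dim Y$. This contradicts Corollary~\ref{cor:Gamma}, and the proof is complete.

\end{document}
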